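\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{rema}[theo]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Zp}{\mathbb{Z}_p}
\newcommand{\Qp}{\mathbb{Q}_p}
\newcommand{\Cp}{\mathbb{C}_p}
\newcommand{\GG}{\mathbb{G}}
\newcommand{\oo}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\s}{\mathfrak{s}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\dlog}{dlog}

\title{Dualizable $K(n)$-local spectra and $p$-adic lens spaces}
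\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that, at every prime and every height $n\geq 2$, a dualizable $K(n)$-local spectrum can have a rational homotopy group of infinite dimension. The examples come from stunted lens spaces indexed by a $p$-adic integer $s$, and finiteness fails for almost every $s$. At height two we use the perfectoid Lubin--Tate curve to decide exactly when it fails: for $s\notin\Z$ the rational homotopy has uncountable dimension if the $p$-adic expansion of $s$ contains arbitrarily long runs of the digit $0$ or of the digit $p-1$, and it vanishes otherwise.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $p$ be a prime, let $n\geq 1$, and let $X$ be a dualizable $K(n)$-local spectrum. One can think about $X$ in two ways, and they lead to different expectations about its homotopy groups.

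\medskip

\textbf{Topological:} $X$ is the $K(n)$-local substitute for a finite complex, since its Morava $K$-theory is finite in each degree. The basic examples are the localizations of finite spectra and of classifying spaces of finite groups, and the invertible spectra.

\medskip

\textbf{Geometric:} $X$ defines a coherent sheaf on Lubin--Tate space, equivariant for the Morava stabilizer group $\GG$. On the generic fibre this is a vector bundle over an open ball, and $\pi_*X\otimes\Q$ is governed by the cohomology of $\GG$ with coefficients in its bounded sections.

\medskip

How large can $\pi_iX$ be? The first picture suggests that it should be small, and there is good evidence for this. When $n=1$ it is always a finitely generated $\Zp$-module. At any height, Barthel--Schlank--Stapleton--Weinstein (\cite{bssw}) showed that the rational homotopy of the $K(n)$-local sphere is an exterior algebra on $n$ generators. Ragimov (\cite{rag}) extended their computation to the $K(n)$-local cochains of any $\pi$-finite space, and again the answer is finite-dimensional. Very recently, the homotopy groups of the localization of any finite spectrum were shown to be finitely generated (\cite{oai}), which answers \cite[Problem 16.2]{hs}. This last theorem cannot hold for all dualizable spectra, because Hovey and Strickland found that it fails for certain invertible ones when $n=2$ and $p\geq 5$ (\cite[\S 15.2]{hs}). Their result counts generators, however, and it leaves the rational question open:
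\begin{center}
\emph{Is $\pi_iX\otimes\Q$ finite-dimensional over $\Qp$ for every dualizable $X$?}
\end{center}
Equivalently, do the dualizable $K(n)$-local spectra form a category with finite-dimensional Hom spaces once $p$ is inverted? We do not know whether the question has appeared in print in this form.

\medskip

The main aim of this paper is to answer it. The answer is negative for every $p$ and every $n\geq 2$, for a reason that is visible in the second picture. Lubin--Tate space with a level structure contains annuli, and the cohomology of $\GG$ resembles de Rham cohomology. On a $p$-adic annulus with coordinate $e$, the de Rham cohomology of the connection with solution $e^s$ is infinite-dimensional when $s\in\Zp$ is a Liouville number (cf. \cite{cla}). We realize $e^s$ as a Thom class.

\subsection{Lens spaces and Diophantine approximation}

Let $L$ be the standard complex line bundle on $B\Z/p$. For $m\in\Z$, the Thom spectrum of $mL$ is the stunted lens space with bottom cell in dimension $2m$. Its $K(n)$-localization $P_m$ interpolates to a family $P_\sigma$ of dualizable spectra indexed by
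\[ \cZ=\varprojlim_j \Z/(p^n-1)p^j=\Zp\times\Z/(p^n-1) \]
(Definition \ref{def:P}). Let $I_n$ be the Gross--Hopkins dual of the sphere, an invertible spectrum, and let $\otimes$ denote the $K(n)$-local smash product. For $s\in\Zp$ we put
\[ X_s=\bigvee_{\sigma\mapsto s} I_n\otimes P_\sigma\otimes L_{K(n)}\Sigma^\infty_+B(\Z/p)^{n-2}, \]
where $\sigma$ runs over the $p^n-1$ elements of $\cZ$ above $s$. This spectrum is dualizable.

\begin{defi}
An element $s\in\Zp$ is \textbf{badly approximable} if there is a $\kappa>0$ such that $|s-m|\geq\kappa/(1+|m|_\infty)$ for all $m\in\Z$. Here $|\cdot|$ is the $p$-adic absolute value and $|\cdot|_\infty$ is the usual one.
\end{defi}

The digits of an integer $m$ are all $0$, or all $p-1$, from position $\lceil\log_p(1+|m|_\infty)\rceil$ onwards. So $s$ is badly approximable exactly when the runs of $0$'s and the runs of $(p-1)$'s in its expansion have bounded length. Such $s$ form a meagre set of Haar measure zero, which contains $\Z_{(p)}\setminus\Z$.

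\begin{theo}\label{thm:A}
Let $n\geq 2$, let $p$ be any prime, and suppose that $s\in\Zp\setminus\Z$ is not badly approximable. Then $\pi_nX_s\otimes\Q$ has uncountable dimension over $\Qp$.
\end{theo}

For example, one may take $s=\sum_j p^{j^2}$. The proof is short. Each integer which approximates $-s$ well contributes a Greek letter element of large order, in the style of \cite{mrw}, and all of these elements lie in the same degree. The idea of letting such elements accumulate at a $p$-adic index goes back to \cite[\S 15.2]{hs}.

\subsection{The converse at height two}

Our second aim is to show that the hypothesis of Theorem \ref{thm:A} is the correct one when $n=2$.

\begin{theo}\label{thm:B}
Let $n=2$, let $p$ be any prime, and suppose that $s\in\Zp$ is badly approximable. Then each group $\pi_iX_s$ is killed by a power of $p$. Consequently, for $s\in\Zp\setminus\Z$ the following are equivalent:
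\begin{enumerate}
\item $s$ is badly approximable;
\item $\pi_*X_s\otimes\Q=0$;
\item $\pi_2X_s\otimes\Q$ is finite-dimensional.
\end{enumerate}
\end{theo}

This is harder, because we need bounds on the cohomology of $\GG$ which remain uniform up to the boundary of Lubin--Tate space. As in \cite{bssw}, we pass through the isomorphism between the Lubin--Tate and Drinfeld towers. At infinite level we trivialize the Morava module by a section written in terms of the Hodge--Tate period $z$. The action of the stabilizer group is then traded for the translation $z\mapsto z+1$, and we are left with a difference equation which can be solved by hand. The dictionary is as follows.

\medskip

\begin{center}
{\footnotesize
\begin{tabular}{|c|c|}
\hline
Differential equations & Height two\\
\hline\hline
an open annulus & Lubin--Tate space with a point of order $p$\\
\hline
its coordinate $e$ & the Euler class of $L$\\
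\hline
the solution $e^s$ & the Thom class $U^\sigma$ of $P_\sigma$\\
\hline
the operator $e\frac{d}{de}+s$ & the difference operator $\Delta_\lambda$ in $z$\\
\hline
$e^m\mapsto (s+m)e^m$ & $(z-\lambda)_m\mapsto(\lambda+m)(z-\lambda)_{m-1}$\\
\hline
\end{tabular}

\smallskip
Table 1.1: A dictionary.}
\end{center}

\medskip

Two of our tools come from Chojecki--Hansen--Johansson (\cite[\S\S 2.4, 2.6]{chj}): the use of the period and of the Hodge--Tate sections as explicit coordinates, and the replacement of a unit at infinite level by a nearby unit of finite level in order to take its $p$-adic powers. We return to finite level with normalized traces, following Scholze's treatment of the anticanonical tower (\cite[\S III.2]{sch3}). We do not prove a converse to Theorem \ref{thm:A} for $n\geq 3$.

\subsection{Conventions and a plan of the paper}

From now on $n\geq 2$. We put $W=W(\mathbb{F}_{p^n})$ and $K=W[1/p]$. We let $E$ be the Morava $E$-theory of the Honda formal group over $\mathbb{F}_{p^n}$, so that $E_0=W[[u_1,\dots,u_{n-1}]]$, with maximal ideal $\m$. The group $\GG$ is the extended stabilizer group, $E^\vee_*X=\pi_*(E\otimes X)$, and $x\in\widetilde{E}^0(\mathbb{CP}^\infty)$ is a fixed coordinate. All group cohomology is continuous. An abelian group is \emph{bounded} if it is killed by a power of $p$.

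If $c$ is a unit in a complete Noetherian local ring with residue field $\mathbb{F}_{p^n}$, then $c^\sigma$ is defined for $\sigma\in\cZ$ by continuity. The image of $\sigma$ in $\Zp$ is always called $s$. The valuation $v$ satisfies $v(p)=1$, and $\oo^+$ and $\oo^{\circ\circ}$ denote power-bounded and topologically nilpotent functions. For $m\geq 0$ we write $(y)_m=y(y-1)\cdots(y-m+1)$ and $(y)_{-m}=1/((y+1)\cdots(y+m))$.

\medskip

We construct the spectra $P_\sigma$ in \S \ref{sec:2} and prove Theorem \ref{thm:A} in \S \ref{sec:3}. The geometry at infinite level is worked out in \S \ref{sec:4}, and \S \ref{sec:5} deduces Theorem \ref{thm:B}. Two lemmas of $p$-adic analysis are postponed to an appendix.

\section{Stunted lens spaces of $p$-adic index}\label{sec:2}

\subsection{Recollections}\label{sec:recall}

We will use the following standard facts.

\smallskip

(a) A $K(n)$-local spectrum $X$ is dualizable if and only if $E^*X$ is finitely generated over $E^*$ (\cite[Theorem 8.6]{hs}). If $E^*X$ is finite free, then $E^\vee_*X$ is its dual module, and $E^{-*}X$ is the Morava module of the dual of $X$.

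\smallskip

(b) Let $M_n$ be the fibre of $L_n\to L_{n-1}$. The spectrum $I_n$ is characterized by $\pi_iF(Y,I_n)=\Hom(\pi_{-i}M_nY,\Q/\Z)$. It is invertible, and there is a $\GG$-equivariant isomorphism $E^\vee_tI_n\cong\Omega^{n-1}_{E_0/W}\otimes_{E_0}E_{t-n-n^2}$ (\cite[Theorem 10.2]{hs}, \cite{st2}).

\smallskip

(c) If $E^\vee_*X$ is finite free, there are spectral sequences
\begin{align}
E_2^{q,t}&=H^q(\GG,E^\vee_tX)\implies\pi_{t-q}X,\label{ss1}\\
E_2^{q,t}&=H^q(\GG,H^n_\m(E^\vee_tX))\implies\pi_{t-q-n}M_nX.\label{ss2}
\end{align}
The first comes from the $K(n)$-local $E$-Adams tower of $X$ (\cite{dh}). The second is obtained by applying $M_n$ to that tower, using $\pi_{t-n}M_nE=H^n_\m(E_t)$ (see \cite{st2}). The tower is nilpotent (\cite[Theorem 8.9]{hs}), so both converge strongly and have a horizontal vanishing line on a finite page.

\smallskip

(d) Let $g\in\GG$ act on the generator $x|_{S^2}$ of $E_2=\widetilde{E}^0(S^2)$ by the factor $t_g\in E_0^\times$. For $\sigma\in\cZ$ there is an invertible spectrum $S^{2\sigma}$ such that $E^0(S^{2\sigma})$ is free on a generator on which $g$ acts by $t_g^\sigma$. These are the $p$-adic spheres of Hopkins--Mahowald--Sadofsky (\cite{hms}; see also \cite[\S 14]{hs} and \cite[\S 2.3]{bssw2}).

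\subsection{The spectra $P_\sigma$}

Recall that $E^0(B\Z/p)=E_0[[x]]/([p](x))$ is finite free over $E_0$. The coordinate $x$ gives a Thom class $U$ of degree $0$ for $L$, and $g(U)=c_gU$, where $c_g$ is the image of the unit $g(x)/x\in E_0[[x]]$. The constant term of $c_g$ is $t_g$.

The group $\widetilde{K}^0(B\Z/p)$ is the inverse limit of the reduced $K$-groups of the skeleta, which are finite $p$-groups (\cite{ati}). Hence $s(L-1)$ makes sense as a map $B\Z/p\to BU$ for any $s\in\Zp$. Let $T_s$ be its Thom spectrum.

\begin{defi}\label{def:P}
For $\sigma\in\cZ$ we put $P_\sigma=S^{2\sigma}\otimes L_{K(n)}T_s$.
\end{defi}

\begin{prop}\label{prop:thom}
The module $E^*(P_\sigma)$ is free over $E^*(B\Z/p)$ on a generator $U^\sigma$ of degree $0$ which satisfies $g(U^\sigma)=c_g^\sigma U^\sigma$. In particular, $P_\sigma$ is dualizable.
\end{prop}

\begin{proof}
The complex orientation of $E$ gives each virtual bundle $\zeta$ of rank $0$ a Thom class $U_\zeta$. The ratio $\theta_g(\zeta)=g(U_\zeta)/U_\zeta$ is a characteristic class which takes sums to products, and $\theta_g(L-1)=c_g/t_g$. On a given skeleton of $B\Z/p$ we have $s(L-1)=m(L-1)$ for all integers $m$ close enough to $s$. Letting $m\to s$, we find that $\theta_g(s(L-1))=(c_g/t_g)^s$ on every skeleton. The $E$-cohomology groups of the skeleta are compact, so there is no $\varprojlim^1$ term, and the identity holds on $B\Z/p$. Now multiply by the cocycle $t_g^\sigma$ of $S^{2\sigma}$.
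\end{proof}

Put $A=(\Z/p)^{n-1}$, and let $Y_\sigma$ be the dual of $P_\sigma\otimes L_{K(n)}\Sigma^\infty_+B(\Z/p)^{n-2}$. Then
\begin{equation}\label{eq:Y}
E^\vee_*Y_\sigma=E_*\otimes_{E_0}E^0(BA)\,U^\sigma,\qquad \pi_nX_s=\bigoplus_{\sigma\mapsto s}\Hom(\pi_{-n}M_nY_\sigma,\Q/\Z).
\end{equation}

Let $a=1+p$, and let $\psi\in\GG$ be the central element with $\psi(x)=[a](x)$. It acts trivially on $E^0(BA)$ and by $a^t$ on $E_{2t}$. Since it is central, it acts trivially on the cohomology of $\GG$ with any coefficients.

\begin{lemm}\label{lem:centre}
If $s\notin\Z$, then the cokernel of the edge map
\[ \pi_{-n}M_nY_\sigma\to H^0(\GG,H^n_\m(E^0(BA))\,U^\sigma) \]
is bounded.
\end{lemm}

\begin{proof}
In $E^0(B\Z/p)$ we have $xc_\psi=x$ and $c_\psi\equiv a \bmod x$. Hence $xc_\psi^\sigma=x$ and $c_\psi^\sigma\equiv a^s\bmod x$, which gives $(c_\psi^\sigma-1)(c_\psi^\sigma-a^s)=0$. Thus $(\psi-a^t)(\psi-a^{t+s})$ kills $E^\vee_{2t}Y_\sigma$, and so $(1-a^t)(1-a^{t+s})$ kills the terms $E_2^{q,2t}$ of \eqref{ss2}. This scalar is nonzero when $t\neq 0$. Every differential leaving $E_r^{0,0}$ therefore has bounded target, and only finitely many of them are nonzero.
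\end{proof}

\subsection{Level structures}

Let $\chi_1,\dots,\chi_{n-1}$ be the standard basis of the character group $A^*$, where $\chi_1$ corresponds to $L$. The ring $E^0(BA)$ classifies homomorphisms from $A^*$ to the universal deformation, and it is finite \'etale over $E_0$ after inverting $p$ (\cite{hkr}). Let $R$ be the quotient which classifies Drinfeld level structures. It is a regular local ring, finite and free over $E_0$, with residue field $\mathbb{F}_{p^n}$ (\cite[\S 4]{dri}, \cite{st1}). We write $\n$ for its maximal ideal.

The ring $R[1/p]$ is a $\GG$-stable direct factor of $E^0(BA)[1/p]$. Multiplying by a suitable multiple of the corresponding idempotent, we get an equivariant $E^0(BA)$-linear map
\begin{equation}\label{eq:iota}
\iota:R\to E^0(BA)
\end{equation}
whose composite with the projection to $R$ is a power of $p$.

Let $e_\chi\in R$ be the Euler class of $\chi\in A^*$, and put $e=e_{\chi_1}$. Thus $g(e)=c_ge$. By the definition of a level structure there is an $f\in R[[x]]$ with
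\begin{equation}\label{eq:level}
[p](x)=f(x)\prod_{\chi\in A^*}(x-e_\chi).
\end{equation}
Let $F_i$ be the span of $\chi_1,\dots,\chi_i$, and put
\[ y_1=e,\qquad y_i=\prod_{\chi\in F_i\setminus F_{i-1}}e_\chi\quad(1<i<n),\qquad y_n=f(0). \]

\begin{lemm}\label{lem:param}
The elements $y_1,\dots,y_n$ form a regular sequence generating an $\n$-primary ideal. Each ideal $(y_i)$ is $\GG$-stable, and $p$ is a unit multiple of $y_1^{p-1}y_2\cdots y_n$.
\end{lemm}

\begin{proof}
For $0\neq\chi\in F_1$ the element $e_\chi$ is a unit multiple of $e$. So the last assertion follows by comparing linear terms in \eqref{eq:level}. Each $g\in\GG$ multiplies each $e_\chi$ by a unit. It fixes $p$ and $R$ is a domain, so it also multiplies $y_n$ by a unit.

All the $y_i$ lie in $\n$. Let $\mathfrak{p}$ be a prime containing them. The $\chi$ with $e_\chi\in\mathfrak{p}$ form a subgroup which meets every $F_i\setminus F_{i-1}$, so this subgroup is $A^*$. By \eqref{eq:level}, the series $[p](x)$ vanishes modulo $\mathfrak{p}$ to order greater than $p^{n-1}$. Hence $\mathfrak{p}\supseteq\m$ and $\mathfrak{p}=\n$. The $y_i$ are thus a system of parameters of a regular local ring.
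\end{proof}

\section{Invariant classes in local cohomology}\label{sec:3}

\subsection{The classes $\eta_{m,j}$}

By Lemma \ref{lem:param}, the \v{C}ech complex of $y_1,\dots,y_n$ gives a $\GG$-equivariant identification
\[ Q:=H^n_\m(R)=R[1/p]\Big/\sum_{i=1}^nR\big[(y_1\cdots\widehat{y_i}\cdots y_n)^{-1}\big]. \]
The class of $y_1^{-b_1}\cdots y_n^{-b_n}$ vanishes if some $b_i\leq 0$. Otherwise its annihilator is $(y_1^{b_1},\dots,y_n^{b_n})$, because the sequence is regular.

For $m\in\Z$ put $\mu(m)=\max(0,\lfloor m/(p-1)\rfloor)$, and for $j\geq 0$ define
\[ \eta_{m,j}=\big[e^mp^{-\mu(m)-j}\big]\in Q. \]

\begin{lemm}\label{lem:eta}
The element $\eta_{m,j}$ has order exactly $p^j$, and the elements $\eta_{m,1}$ for $m\in\Z$ are pairwise distinct. There is an integer $d\geq1$, independent of $m$ and $j$, such that $\n^{d(|m|_\infty+j)}$ kills $\eta_{m,j}$.
\end{lemm}

\begin{proof}
Up to a unit, $\eta_{m,j}$ is the class with
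\[ b_1=(p-1)(\mu(m)+j)-m,\qquad b_2=\dots=b_n=\mu(m)+j. \]
For $j\geq 1$ all the $b_i$ are positive. For $j=0$ we have $b_1\leq 0$ if $m\geq 0$, and $b_2=0$ if $m<0$; this is where we use that $n\geq 2$. Since $p\eta_{m,j+1}=\eta_{m,j}$, the order is $p^j$. The annihilator of $\eta_{m,1}$ determines the $b_i$, and hence determines $m=(p-1)b_2-b_1$.

Finally, choose $d_0$ with $\n^{d_0}\subseteq(y_1,\dots,y_n)$. Then $\n^{d_0\sum b_i}$ kills $\eta_{m,j}$, and $\sum b_i\leq(p+n)(|m|_\infty+j)$.
\end{proof}

\begin{prop}\label{prop:inv}
Let $j\geq 1$, and suppose that $m\in\Z$ satisfies
\begin{equation}\label{eq:approx}
d\,(|m|_\infty+j)\,|s+m|\leq p^{-j}.
\end{equation}
Let $\sigma\in\cZ$ be the element above $s$ with $\sigma\equiv -m\bmod p^n-1$. Then $\eta_{m,j}U^\sigma$ is fixed by $\GG$.
\end{prop}

\begin{proof}
We have $g(\eta_{m,j}U^\sigma)=c_g^{\sigma+m}\eta_{m,j}U^\sigma$. Let $l\geq 0$ be minimal with $p^l\geq d(|m|_\infty+j)$. By Lemma \ref{lem:eta} it is enough to show that $c_g^{\sigma+m}\equiv 1\bmod(p^j,\n^{p^l})$.

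If $c\in 1+\n$, then $c^{p^l}\equiv 1\bmod(p,\n^{p^l})$, and therefore $c^{p^{l+j-1}}\equiv 1\bmod(p^j,\n^{p^l})$. We apply this to $c=c_g^{p^n-1}$. By \eqref{eq:approx} we have $v(s+m)\geq l+j-1$, so $c_g^{\sigma+m}$ is a $\Zp$-power of $c^{p^{l+j-1}}$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:A}}

Put $\Theta=\bigoplus_{\sigma\mapsto s}H^0(\GG,Q\,U^\sigma)$. By hypothesis, the numbers $(1+|m|_\infty)|s+m|$ are positive and have infimum zero. So for each $j\geq1$ there are infinitely many $m$ which satisfy \eqref{eq:approx}. By Lemma \ref{lem:eta} and Proposition \ref{prop:inv}, they give infinitely many elements of order $p$ in $p^{j-1}\Theta$. We may therefore choose inductively elements $\vartheta_j\in\Theta$ of order $p^j$ such that the $p^{j-1}\vartheta_j$ are linearly independent over $\mathbb{F}_p$. They define an injection $\bigoplus_{j\geq 1}\Z/p^j\to\Theta$, and dually a surjection
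\[ \Hom(\Theta,\Q/\Z)\twoheadrightarrow\prod_{j\geq 1}\Z/p^j. \]
Take an uncountable family of infinite subsets of $\Z_{\geq 1}$ with pairwise finite intersections. Their characteristic functions are $\Zp$-linearly independent elements of the product. Hence $\Hom(\Theta,\Q/\Z)\otimes\Q$ has uncountable dimension.

By Lemma \ref{lem:centre} and \eqref{eq:iota}, the natural map $\bigoplus_{\sigma\mapsto s}\pi_{-n}M_nY_\sigma\to\Theta$ has bounded cokernel. By \eqref{eq:Y}, its dual is a map $\Hom(\Theta,\Q/\Z)\to\pi_nX_s$ with bounded kernel. This proves the theorem. \qed

\section{The Lubin--Tate annulus at infinite level}\label{sec:4}

For the rest of the paper $n=2$, so that $R=E_0[[e]]/([p](e)/e)$. Put $y=p/e^{p-1}$, which is a unit multiple of $f(0)$. By \eqref{eq:level}, $f(0)$ maps to a uniformizer of $R/(e)=\mathbb{F}_{p^2}[[u_1]]$. It follows that
\[ R=W[[e,y]]/(e^{p-1}y-p). \]
The generic fibre $\cA$ of $R$ is thus the open annulus $0<v(e)<1/(p-1)$ over $K$, and $R=\oo^+(\cA)$. It is finite \'etale over the Lubin--Tate disc $\cD$.

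We let $G\subset\GG$ be the normal subgroup of automorphisms of the Honda group of reduced norm $1$. It acts $K$-linearly. For $g\in G$, the residue of $g(e)/e$ in $\mathbb{F}_{p^2}^\times$ has order dividing $p+1$.

\subsection{The two towers}

Let $H$ be the universal $p$-divisible group, and let $\omega=\omega_{H^\vee}$. We need the following results of Faltings, Fargues, Gross--Hopkins, Scholze and Weinstein.

\begin{theo}\label{thm:towers}
There is a perfectoid space $\cM$ over $\Cp$, with commuting actions of $G$ and $\SL_2(\Qp)$, which has the following properties.
\begin{enumerate}
\item $\cM\to\cD_{\Cp}$ is the $G$-equivariant $\SL_2(\Zp)$-torsor of bases $(\alpha_1,\alpha_2)$ of $T_pH$ with prescribed determinant. The preimage of a closed disc is affinoid perfectoid, and functions of finite level are dense on it.
\item The period map $\cD_{\Cp}\to\mathbb{P}^1$ is \'etale and $G$-equivariant, with $G$ acting on $\mathbb{P}^1$ through $\SL_2$. Its pullback to $\cM$ is $\SL_2(\Qp)$-invariant, and it identifies $\omega$ equivariantly with the pullback of $\oo(-1)$.
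\item The images $\s_1,\s_2\in H^0(\cM,\omega)$ of $\alpha_1,\alpha_2$ under the Hodge--Tate map are $G$-invariant. For $\gamma=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)\in\SL_2(\Qp)$ we have $\gamma^*\s_1=a\s_1+c\s_2$ and $\gamma^*\s_2=b\s_1+d\s_2$. If $\eta$ generates $\omega$ over $E_0$, then $|p|^2\leq\max_i|\s_i/\eta|\leq 1$ at every point.
\item The ratio $\s_1/\s_2$ makes $\cM$ a pro-\'etale $G$-torsor over the Drinfeld half-plane $\cH=\mathbb{P}^1_{\Cp}\setminus\mathbb{P}^1(\Qp)$.
\end{enumerate}
\end{theo}

Here $\cM$ is a fibre of the determinant map on Lubin--Tate space at infinite level. For (1) see \cite{wei} and \cite[\S 6.4]{sw}, and for (2) see \cite{gh} and \cite[\S 6]{sw}. The estimate in (3) is Fargues's bound on the cokernel of the Hodge--Tate map (\cite[Th\'eor\`eme II.1.1]{fgl}, \cite{far2}). For (4) see \cite{fal}, \cite{fgl} and \cite[\S 7.2]{sw}.

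\medskip

We use the coordinate $z=\s_1/(p\s_2)$ on $\cH$, so that
\[ \gamma^*z=\frac{az+c/p}{pbz+d}. \]
Let $\Gamma\subset\SL_2(\Zp)$ be the pro-$p$ group defined by $a\equiv d\equiv 1$ and $c\equiv 0\bmod p$. It is the stabilizer of $\alpha_1\bmod p$, so $\cM/\Gamma=\cA_{\Cp}$. It acts by isometries on the disc $|z|<p$ and preserves $\Zp$.

\begin{rema}\label{rem:sym}
Replacing $(\s_1,\s_2)$ by $(p\s_2,\s_1)$ replaces $z$ by $z'=1/(pz)$. The formula for $\gamma^*z'$ is obtained from that for $\gamma^*z$ by the automorphism $(a,b,c,d)\mapsto(d,c/p,pb,a)$ of $\SL_2(\Qp)$, which preserves $\Gamma$. Thus every argument below on the region $|z|<p$ has a mirror image on the region $|z'|<p$.
\end{rema}

Define the \emph{depth} $\delta$ on $\cH$ by
\[ \delta=\max_{a\in\Zp}v(z-a)\ \text{ if }|z|<p,\qquad \delta=-1-\max_{a\in\Zp}v(z'-a)\ \text{ if }|z'|<p. \]
The two regions are $\{\delta>-1\}$ and $\{\delta<0\}$, and on their overlap both formulas give $v(z)$. The function $\delta$ is $\Gamma$-invariant.

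We write $\Omega^1$ for the pullback to $\cM$ of the differentials at any finite level. Let $N\subset\Gamma$ be the closed subgroup generated by $\gamma_0=\left(\begin{smallmatrix}1&0\\p&1\end{smallmatrix}\right)$, and let $h=\mathrm{diag}(p,p^{-1})$. Thus $\gamma_0^*z=z+1$ and $h^*z=p^2z$.

\begin{lemm}\label{lem:theta}
There is a generator $\theta$ of $\Omega^1$ which is fixed by $G\times N$ and satisfies $h^*\theta=p^{-2}\theta$. On $\{\delta>-1\}$, the function $|\theta/\dlog e|$ is bounded above and below by positive constants.
\end{lemm}

\begin{proof}
Theorem \ref{thm:towers}(2) gives an isomorphism $\omega^{2}\cong\Omega^1$ on $\cD_{\Cp}$, whose pullback to $\cM$ is equivariant for both groups. We take $\theta=\s_2^2$. On $\{\delta>-1\}$ we have $|\s_1/\s_2|<1$, so $|p|^2\leq|\s_2/\eta|\leq 1$. The function $\eta^2/\dlog e$ is a unit on $\cA_{\Cp}$. Its absolute value is therefore a constant times a power of $|e|$, and so it is bounded above and below.
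\end{proof}

\subsection{The period and the Euler class}

Recall that every unit on a closed annulus with coordinate $e$ lies in $\Cp^\times e^{\Z}(1+\oo^{\circ\circ})$. Our closed annuli and intervals always have two distinct ends. The next lemma uses the approximation argument of \cite[\S 2.6]{chj}.

\begin{lemm}\label{lem:approx}
Let $Z\subset\cA_{\Cp}$ be a closed annulus with preimage $Z_\infty\subset\cM$, and let $w$ be a unit on $Z_\infty$ with $|\gamma^*w|=|w|$ for all $\gamma\in\Gamma$.
\begin{enumerate}
\item There is a $\beta\in\Q$ such that $v(w)-\beta v(e)$ is constant.
\item If $\beta\in\Z$ and $\gamma^*w/w\in 1+\oo^{\circ\circ}$ for all $\gamma\in\Gamma$, then $w\in\Cp^\times e^\beta(1+\oo^{\circ\circ})$.
\end{enumerate}
\end{lemm}

\begin{proof}
By Theorem \ref{thm:towers}(1) there are an open normal subgroup $\Gamma'\subseteq\Gamma$ and a unit $w'$ on $Z_\infty/\Gamma'$ with $w'/w\in 1+\oo^{\circ\circ}$. Write $[\Gamma:\Gamma']=p^l$. The norm $w''=\prod_{\gamma\in\Gamma/\Gamma'}\gamma^*w'$ is a unit on $Z$, so it lies in $ce^b(1+\oo^{\circ\circ})$ for some $c\in\Cp^\times$ and $b\in\Z$. As $|w''|=|w|^{p^l}$, we get (1) with $\beta=b/p^l$. In case (2) we have $w''/w^{p^l}\in 1+\oo^{\circ\circ}$. So the $p^l$-th power of $w/(c^{1/p^l}e^\beta)$ lies in $1+\oo^{\circ\circ}$, and then so does this function itself.
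\end{proof}

Let $\Phi:\mathbb{R}\to\mathbb{R}$ be the continuous function which is the identity on $[-1,0]$ and is linear of slope $p^{-i}$ on $[i-1,i]$ and on $[-1-i,-i]$ for $i\geq 1$. It satisfies $\Phi(-1-t)=-1-\Phi(t)$, and its image is an open interval of length $(p+1)/(p-1)$. Let $k\geq 1$, and let $a$ run over any set of representatives of $\Zp/p^k$. Counting the $a$ with $v(z-a)>t$ for each $t$, we find
\begin{equation}\label{eq:Phi}
\sum_av(z-a)=p^k\Phi(\delta)\qquad\text{for }-1<\delta\leq k.
\end{equation}

The following is a special case of Fargues's comparison of the skeleta of the two towers (\cite{far1}). We include a direct proof.

\begin{prop}\label{prop:depth}
For one of the two choices $\xi=e^{\pm 1}$, the function $\Phi(\delta)-(p+1)v(\xi)$ is constant on $\cM$.
\end{prop}

\begin{proof}
Put $w_k=(z)_{p^k}/\prod_{a=0}^{p^k-1}(1-paz)$. By \eqref{eq:Phi} and its mirror image, $v(w_k)=p^k\Phi(\delta)$ for $-1-k\leq\delta\leq k$. Given a closed annulus $Z$, this range contains the quasicompact set $Z_\infty$ when $k$ is large. By Lemma \ref{lem:approx}(1), $\Phi(\delta)$ is an affine function of $v(e)$ on every $Z_\infty$, and hence on $\cM$. Now $\cM$ surjects onto both $\cH$ and $\cA_{\Cp}$. So the values of $\Phi(\delta)$ and of $v(e)$ are dense in intervals of lengths $(p+1)/(p-1)$ and $1/(p-1)$, and the slope is $\pm(p+1)$.
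\end{proof}

We fix this choice of $\xi$. For a compact interval $J$ with rational endpoints, let $\cH_J\subset\cH$ be the affinoid $\{\delta\in J\}$ and let $\cM_J$ be its preimage. By the proposition, $\cM_J$ is also the preimage of a closed annulus $Z_J\subset\cA_{\Cp}$. In particular it is affinoid perfectoid.

\subsection{Normalized traces}

Let $J\subset(-1,\infty)$. For $j\geq 0$ let $\Gamma_j\subseteq\Gamma$ be the subgroup defined by $b\equiv 0\bmod p^{2j}$, and put
\[ \Gamma_\infty=\bigcap_j\Gamma_j,\qquad Z_J^{(j)}=\cM_J/\Gamma_j,\qquad \xi_j=(h^j)^*\xi. \]

\begin{lemm}\label{lem:shift}
The element $h^j$ induces a $G$-equivariant isomorphism $Z_J^{(j)}\cong Z_{J+2j}$. Thus $Z_J^{(j)}$ is an annulus with coordinate $\xi_j$. Moreover:
\begin{enumerate}
\item $\xi\in\Cp^\times\,\xi_j^{p^{2j}}\nu_j$ for some $\nu_j\in 1+\oo^{\circ\circ}(Z_J^{(j)})$;
\item $|p^{-2j}\theta/\dlog\xi_j|$ is bounded above and below on $\cM_J$ by positive constants independent of $j$.
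\end{enumerate}
\end{lemm}

\begin{proof}
The affinoid $\cH_{J+2j}$ is the disjoint union of its intersections with the discs $v(z-a)>2j-1$ for $a\in\Zp/p^{2j}$. The piece with $a=0$ is $p^{2j}\cH_J$. The group $\Gamma$ permutes the pieces transitively, and the stabilizer of this one is defined by $c\equiv 0\bmod p^{2j+1}$. That subgroup is $h^{-j}\Gamma_jh^j$, which proves the first claim.

On $\{\delta>-1\}$ we have $(h^j)^*\delta=\delta+2j$, and $\Phi(\delta+2j)-p^{-2j}\Phi(\delta)$ is constant. By Proposition \ref{prop:depth}, the unit $\xi/\xi_j^{p^{2j}}$ on $Z_J^{(j)}$ has constant absolute value, and (1) follows. For (2), pull back the estimate of Lemma \ref{lem:theta} by $h^j$.
\end{proof}

Let $\widetilde{\oo}_J$ be the completion of $\bigcup_j\oo(Z_J^{(j)})$ for the supremum norm, and let $\widetilde{\oo}_J^+$ be its unit ball.

\begin{prop}\label{prop:trace}
\begin{enumerate}
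\item For every $i$ there is a $G$-equivariant $\oo(Z_J^{(i)})$-linear retraction $\widetilde{\oo}_J\to\oo(Z_J^{(i)})$, whose norm is bounded independently of $i$.
\item For every $r\geq1$, the map $\widetilde{\oo}_J^+/p^r\to R\Gamma(\Gamma_\infty,\oo^+(\cM_J)/p^r)$ is an almost isomorphism.
\end{enumerate}
\end{prop}

\begin{proof}
For $j\geq i$ write $\dlog\xi_i=\epsilon_{ij}\dlog\xi_j$. By Lemma \ref{lem:shift}(2) we have $|\epsilon_{ij}|\leq C|p|^{2(j-i)}$, with $C$ independent of $i$ and $j$.

The map $Z_J^{(j)}\to Z_J^{(i)}$ is finite \'etale of degree $p^{2(j-i)}$. Its trace on $1$-forms preserves residues: it sends exact forms to exact forms, and the norm of $\xi_j$ lies in $\Cp^\times\xi_i(1+\oo^{\circ\circ})$. So for $f\in\oo(Z_J^{(j)})$, the coefficient of $\xi_i^m$ in $\Tr(f)$ is the constant term of $f\xi_i^{-m}\epsilon_{ij}$ as a Laurent series in $\xi_j$. Estimating this constant term on each circle, we see that $p^{-2(j-i)}\Tr$ has norm at most $C$. These operators are compatible as $j$ varies, and (1) follows.

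Next let $f\in\oo^+(Z_J^{(i)})$, and write $f=\sum a_m\xi_j^m$ for a large $j$. Then $\sum ma_m\xi_j^m=\epsilon_{ij}\,df/\dlog\xi_i$ has norm at most $|p|$. Hence the terms of $f$ with $p\nmid m$ vanish modulo $p$, and the other terms are $p$-th powers. So Frobenius is surjective on $\widetilde{\oo}_J^+/p$, and $\widetilde{\oo}_J$ is perfectoid. The space $\cM_J$ is a profinite \'etale $\Gamma_\infty$-torsor over the corresponding affinoid perfectoid space $\varprojlim_jZ_J^{(j)}$. Now (2) is a consequence of almost purity (\cite[Theorem 7.9]{sch0}, \cite[Lemma 4.10]{sch2}).
\end{proof}

\subsection{An invariant generator}

Fix $\sigma\in\cZ$. Let $[\xi^\sigma]$ be a symbol on which $g\in\GG$ acts by the factor $(g(\xi)/\xi)^\sigma$, and put
\[ \ell=[\xi^\sigma]\dlog\xi,\qquad V_\sigma=R\,\ell,\qquad\Lambda(J)=\oo^+(Z_J)\,\ell. \]
The derivation $e\,d/de$ maps $R$ into $\n$, so $\GG$ multiplies $\ell$ by units of $R$. Thus $V_\sigma$ is a $\GG$-module and $\Lambda(J)$ is a $G$-module. The action of $G$ depends only on the image of $\sigma$ in $\Zp\times\Z/(p+1)$.

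For $J\subset(-1,\infty)$, Lemma \ref{lem:shift} identifies $\Lambda(J+2j)$ with $\oo^+(Z_J^{(j)})\,\ell_j$, where $\ell_j=[\xi_j^\sigma]\dlog\xi_j$. We let $\Gamma_\infty$ act trivially on the symbol $[\xi_j^\sigma]$, and hence on $\ell_j$.

\begin{prop}\label{prop:gen}
Let $J_0\subset(-1,\infty)$, and let $k>\max J_0$ be a positive integer. For each $j\geq 0$ there are $\lambda_j\in p^k\Zp$ and a generator $\mathfrak{g}_j$ of $\oo(\cM_{J_0})\,\ell_j$ with the following properties.
\begin{enumerate}
\item $\mathfrak{g}_j$ is fixed by $G$, the lattice $\oo^+(\cM_{J_0})\mathfrak{g}_j$ is stable under $\Gamma_\infty$, and
\[ \gamma_0^*\mathfrak{g}_j=\frac{z+1}{z+1-\lambda_j}\,\mathfrak{g}_j. \]
\item $|\mathfrak{g}_j/\ell_j|$ is bounded above and below by positive constants independent of $j$.
\item If $s$ is badly approximable, then there is a $\kappa'>0$ such that $|\lambda_j+m|\geq\kappa'/(1+|m|_\infty)$ for all $j\geq 0$ and $m\in\Z$.
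\end{enumerate}
\end{prop}

\begin{proof}
Put $w=(z)_{p^k}$. If $a\equiv a'\bmod p^k$ in $\Zp$, then $(z-a')/(z-a)\in 1+p^{k-\max J_0}\oo^+$ on $\cH_{J_0}$. For $\gamma\in\Gamma$ we also have $(\gamma^*z-\gamma(a))/(z-a)\in 1+\oo^{\circ\circ}$, and $\gamma$ permutes $\Zp/p^k$. It follows that $\gamma^*w/w\in 1+\oo^{\circ\circ}$. By \eqref{eq:Phi}, Proposition \ref{prop:depth} and Lemma \ref{lem:approx}(2), there is a constant $c$ with $cw\,\xi^{-(p+1)p^k}\in 1+\oo^{\circ\circ}(\cM_{J_0})$.

For $\lambda\in p^k\Z_{\geq 0}$ put
\[ \rho_\lambda=c^{\lambda/p^k}(z)_\lambda\,\xi^{-(p+1)\lambda}=\prod_{0\leq i<\lambda/p^k}c\,w(z-ip^k)\,\xi^{-(p+1)p^k}. \]
The factors lie in $1+p^\epsilon\oo^+(\cM_{J_0})$ for a fixed $\epsilon>0$, and they extend to a continuous function of $i\in\Zp$. Modulo $p^r$ they thus form a sequence of $p$-power period in a group of $p$-power exponent. The partial products then have $p$-power period as well. So $\lambda\mapsto\rho_\lambda$ extends to a continuous map $p^k\Zp\to 1+p^\epsilon\oo^+(\cM_{J_0})$. The identities
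\begin{equation}\label{eq:rho}
g(\rho_\lambda)=\Big(\frac{g(\xi)}{\xi}\Big)^{-(p+1)\lambda}\rho_\lambda\quad(g\in G),\qquad\gamma_0^*\rho_\lambda=\frac{z+1}{z+1-\lambda}\,\rho_\lambda
\end{equation}
are clear for $\lambda\in p^k\Z_{\geq 0}$, and they hold in general by continuity.

Now write, in $\Zp\times\Z/(p+1)$,
\[ \sigma=m_j+(p+1)p^{2j}\lambda_j,\qquad m_j\in\Z,\quad 0\leq m_j<(p+1)p^{2j+k},\quad\lambda_j\in p^k\Zp. \]
For a constant $a_j\in\Cp^\times$ to be chosen, put
\[ \mathfrak{g}_j=a_j\,\rho_{\lambda_j}\,\nu_j^{(p+1)\lambda_j}\,\xi_j^{-m_j}\,[\xi_j^\sigma]\,\theta. \]
By Lemma \ref{lem:shift}(1), $g\in G$ multiplies $\nu_j^{(p+1)\lambda_j}\xi_j^{-m_j}[\xi_j^\sigma]$ by $(g(\xi)/\xi)^{(p+1)\lambda_j}$, while $\Gamma_\infty$ fixes this product. Also $\Gamma_\infty$ multiplies $\theta=\s_2^2$ by elements of $\Zp^\times$. So (1) follows from \eqref{eq:rho} and Lemma \ref{lem:theta}.

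On $\cM_{J_0}$ the values of $v(\xi_j)$ lie in an interval of length at most $p^{-2j}$. Hence those of $m_jv(\xi_j)$ lie in an interval of length at most $(p+1)p^k$. Together with Lemma \ref{lem:shift}(2), this gives (2) for a suitable choice of $a_j$. Finally,
\[ |\lambda_j+m|=p^{2j}\,|s-m_j+(p+1)p^{2j}m|\geq\frac{p^{2j}\kappa}{1+m_j+(p+1)p^{2j}|m|_\infty}, \]
so (3) holds with $\kappa'=\kappa/((p+1)p^k)$.
\end{proof}

\section{Bounded torsion at height two}\label{sec:5}

In this section $s$ is badly approximable. We write $J'\Subset J$ if $J'$ lies in the interior of $J$.

\subsection{A uniform local vanishing theorem}

\begin{prop}\label{prop:local}
Let $q\geq 0$ and $J'\Subset J\subset(-1,\infty)$. There is a power of $p$ which kills the restriction map
\[ H^q(G,\Lambda(J+2j)/p^r)\to H^q(G,\Lambda(J'+2j)/p^r) \]
for all $j\geq 0$ and $r\geq 1$. The same holds for $J\subset(-\infty,0)$, with $-2j$ in place of $2j$.
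\end{prop}

\begin{proof}
The second statement is the mirror image of the first (Remark \ref{rem:sym}), in which $\xi$ and $\sigma$ become $\xi^{-1}$ and $-\sigma$. For the first, fix $J_0\subset(-1,\infty)$, and take $k$, $\lambda_j$ and $\mathfrak{g}_j$ as in Proposition \ref{prop:gen}.

By a \emph{system} we mean a family of abelian groups $F_{j,r}(J)$, contravariant in $J\subseteq J_0$. Call it \emph{negligible} if for all $J'\Subset J$ the maps $F_{j,r}(J)\to F_{j,r}(J')$ are killed by a power of $p$ independent of $j$ and $r$. Subsystems and quotients of negligible systems are negligible. So are extensions, as one sees by inserting a third interval between $J'$ and $J$. We must show that $H^q(G,\oo^+(Z_J^{(j)})\ell_j/p^r)$ is negligible.

\medskip

\noindent\emph{Step 1: the group $G$.} As $\cM_J$ is an affinoid perfectoid $G$-torsor over $\cH_J$, we have
\[ H^q(G,\oo(\cM_J))=H^q(\cH_{J,\text{pro\'et}},\widehat{\oo})\cong\Omega^q(\cH_J) \]
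by \cite[Lemma 4.10]{sch2} and \cite[Proposition 3.23]{sch1}; we ignore the Tate twist. This module is free on $1$ for $q=0$, free on $dz$ for $q=1$, and zero for $q\geq 2$. Choose $\zeta\in H^1(G,\oo^+(\cM_{J_0}))$ which maps to a nonzero constant multiple of $dz$. After multiplying it by a power of $p$ we may assume that $\gamma_0$ fixes it.

We apply the open mapping theorem to the Banach complex of continuous cochains. It shows that the injections $\oo^+(\cH_J)\to H^q(G,\oo^+(\cM_J))$, given by $1$ and $\zeta$ for $q=0,1$, have bounded cokernel, and that $H^q(G,\oo^+(\cM_J))$ is bounded for each $q\geq 2$. Since $G$ fixes $\mathfrak{g}_j$, we obtain $N$-equivariant maps
\[ \oo^+(\cH_J)\mathfrak{g}_j/p^r\to H^q(G,\oo^+(\cM_J)\mathfrak{g}_j/p^r)\qquad(q=0,1), \]
compatible with restriction. Their kernels and cokernels are killed by a power of $p$ independent of $j$ and $r$. The same is true of the right hand side for each $q\geq 2$.

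\medskip

\noindent\emph{Step 2: the group $\Gamma_\infty$.} The cohomology of $N\cong\Zp$ is given by the kernel and cokernel of $\gamma_0-1$. By Proposition \ref{prop:gen}(1) we have $(\gamma_0-1)(f\mathfrak{g}_j)=(\Delta_{\lambda_j}f)\mathfrak{g}_j$ for $f\in\oo^+(\cH_J)$, where
\[ (\Delta_\lambda f)(z)=\frac{z+1}{z+1-\lambda}f(z+1)-f(z). \]
By Proposition \ref{prop:gen}(3) and Lemma \ref{lem:diff}, the systems $H^q(N,\oo^+(\cH_J)\mathfrak{g}_j/p^r)$ are negligible. Step 1 and the Hochschild--Serre spectral sequence now show that $H^q(G\times N,\oo^+(\cM_J)\mathfrak{g}_j/p^r)$ is negligible for every $q$.

The subgroup $N$ is normal in $\Gamma_\infty$. A map of $\Gamma_\infty/N$-modules which is killed by $p^c$ induces maps on cohomology which are killed by $p^c$. So a second spectral sequence shows that $H^q(G\times\Gamma_\infty,\oo^+(\cM_J)\mathfrak{g}_j/p^r)$ is negligible. By Proposition \ref{prop:gen}(2), this remains true with $\ell_j$ in place of $\mathfrak{g}_j$.

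\medskip

\noindent\emph{Step 3: return to finite level.} Consider the maps
\[ H^q(G,\oo^+(Z_J^{(j)})\ell_j/p^r)\to H^q(G,\widetilde{\oo}_J^+\ell_j/p^r)\to H^q(G\times\Gamma_\infty,\oo^+(\cM_J)\ell_j/p^r). \]
By Proposition \ref{prop:trace}, the kernel of the first is killed by a power of $p$ independent of $j$ and $r$, and the second is an almost isomorphism. The last system is negligible, and hence so is the first.
\end{proof}

\subsection{Gluing}

\begin{theo}\label{thm:bounded}
For every $q\geq 0$, the groups $H^q(G,V_\sigma)$ and $H^q(\GG,V_\sigma)$ are bounded.
\end{theo}

\begin{proof}
For $i\in\Z$ and $\epsilon\in\{\frac13,\frac14,\frac15\}$ put
\[ J_i(\epsilon)=[i-\tfrac12-\epsilon,\ i+\tfrac12+\epsilon],\qquad O_i(\epsilon)=J_{i-1}(\epsilon)\cap J_i(\epsilon). \]
These intervals lie in $(-1,\infty)$ for $i\geq 0$ and in $(-\infty,0)$ for $i<0$. They are even translates of finitely many intervals. So by Proposition \ref{prop:local} there is a single $p^c$ which kills, for all $i$ and $r$ and in degrees $q-1$ and $q$, the restriction maps from $J_i(\frac13)$ to $J_i(\frac14)$ and from $O_i(\frac14)$ to $O_i(\frac15)$.

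Fix $l\geq 1$ and put $J(\epsilon)=\bigcup_{-l\leq i\leq l}J_i(\epsilon)$. The sequence
\[ 0\to\Lambda(J(\epsilon))\to\bigoplus_{-l\leq i\leq l}\Lambda(J_i(\epsilon))\to\bigoplus_{-l<i\leq l}\Lambda(O_i(\epsilon))\to 0 \]
is exact. Indeed, a power-bounded Laurent series on an overlap is the sum of its nonnegative part and its negative part, and these extend power-boundedly to the two sides. The terms are torsion-free, so the sequence stays exact modulo $p^r$.

Let $\alpha\in H^q(G,V_\sigma)$, and consider its images modulo $p^r$. The image of $p^c\alpha$ on each $J_i(\frac14)$ is zero. Its image on $J(\frac14)$ is therefore the boundary of a class of degree $q-1$ on the $O_i(\frac14)$. It follows that $p^{2c}\alpha$ maps to zero in $H^q(G,\Lambda(J(\frac15))/p^r)$. As $l$ and $r$ are arbitrary, Lemma \ref{lem:descent} gives $p^{2c+1}\alpha=0$.

The statement for $\GG$ follows from the Hochschild--Serre spectral sequence for profinite modules (\cite{syw}).
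\end{proof}

\subsection{Proof of Theorem \ref{thm:B}}

Let $\sigma$ lie above $s$. By \S \ref{sec:recall}, the Morava module of $I_2\otimes P_\sigma$ is even, and
\[ E^\vee_{6+2t}(I_2\otimes P_\sigma)=E_{2t}\otimes_{E_0}\Omega^1_{E_0/W}\otimes_{E_0}\Hom_{E_0}(E^0(P_\sigma),E_0). \]
We have $E^0(B\Z/p)[1/p]=E_0[1/p]\times R[1/p]$. The second factor is finite \'etale over $E_0[1/p]$. So it is self-dual under the trace form, and $\Omega^1_{E_0/W}\otimes_{E_0}R[1/p]=R[1/p]\dlog e$. By Proposition \ref{prop:thom}, after inverting $p$ the module above is equivariantly isomorphic to
\[ \big(E_{2t}\otimes\Omega^1_{E_0/W}\otimes E^0(S^{-2\sigma})\big)\oplus\big(E_{2t}\otimes V_{\mp\sigma}\big), \]
where the sign corresponds to $\xi=e^{\pm 1}$. Both modules are finite free over $E_0$. There are therefore equivariant maps in both directions whose composites are a power of $p$.

The central element $\psi$ acts on the first summand by $(1+p)^{t-s}$, which is not $1$ because $s\notin\Z$. It acts on the second by $(1+p)^t$. So the cohomology of both summands is bounded, except possibly for the second when $t=0$. That case is Theorem \ref{thm:bounded}, since $-s$ is also badly approximable. Every term $E_2^{q,t}$ of \eqref{ss1} is thus bounded, and by the vanishing line so is every $\pi_i(I_2\otimes P_\sigma)$.

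This proves the first assertion, and with it (1)$\Rightarrow$(2). The implication (2)$\Rightarrow$(3) is trivial, and (3)$\Rightarrow$(1) is Theorem \ref{thm:A}. \qed

\medskip

We close with the case that our method leaves open.

\medskip

\noindent\textbf{Question}: For $n\geq 3$, which badly approximable $s$ make $\pi_*X_s\otimes\Q$ finite-dimensional?

\section{Appendix}

Here we prove the two analytic lemmas used in \S \ref{sec:5}. We keep the notation of \S \ref{sec:4}.

\subsection{A difference equation}

\begin{lemm}\label{lem:diff}
Let $J'\Subset J\subset(-1,k)$ and $\kappa'>0$. Suppose that $\lambda\in p^k\Zp$ satisfies $|\lambda+m|\geq\kappa'/(1+|m|_\infty)$ for all $m\in\Z$. Then there is a continuous linear map $S:\oo(\cH_J)\to\oo(\cH_{J'})$ such that $S\Delta_\lambda$ and $\Delta_\lambda S$ both equal the restriction map. The norm of $S$ is bounded in terms of $J$, $J'$, $k$ and $\kappa'$ only.
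\end{lemm}

\begin{proof}
Put $f_m=(z-\lambda)_m$ for $m\in\Z$. The identities $(y+1)_m=(y+1)(y)_{m-1}$ and $(y)_m=(y-m+1)(y)_{m-1}$ give
\[ \Delta_\lambda f_m=(\lambda+m)f_{m-1}. \]
We define $S$ on the span $\mathcal{R}$ of the $f_m$ by $Sf_m=f_{m+1}/(\lambda+m+1)$. It is enough to show that $\mathcal{R}$ is dense in $\oo(\cH_J)$ and to bound $S$ on $\mathcal{R}$.

The space $\mathcal{R}$ consists of the rational functions whose finite poles are simple and lie in $\lambda-\Z_{\geq 1}$. Its closure contains $(z-a)^{-1}$ for all $a\in\Zp$. Differentiating in $a$, we see that it contains all $(z-a)^{-i}$, and hence contains $\Cp[z,w^{-1}]$ with $w=(z)_{p^k}$. This ring is dense, because $\cH_J$ is the locus $v(w)\in p^k\Phi(J)$ in the affine line.

The constants $c_i$ below do not depend on $\lambda$ or $m$. Grouping the factors of $f_m$ into blocks of $p^k$ and using \eqref{eq:Phi}, we get
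\begin{equation}\label{eq:fm}
|v(f_m)-m\Phi(\delta)|_\infty\leq c_0\quad\text{on }\cH_J.
\end{equation}
The sum of the residues of $f_l/f_{m+1}$ at its finite poles is $1$ if $l=m$. It is $0$ otherwise, since the function is then a polynomial or has degree at most $-2$. So if $f=\sum a_mf_m\in\mathcal{R}$, then $a_m$ is the sum of the residues of $f/f_{m+1}$ at points of $\Zp$.

Suppose that $f$ has norm at most $1$, and let $t\in J$ be rational but not an integer. Group the poles according to the discs $v(z-a)>t$ with $a\in\Zp$. The circle $v(z-a)=t$ lies in $\{\delta=t\}$, and the sum of the residues in the disc is the coefficient of $(z-a)^{-1}$ in the Laurent expansion on this circle. With \eqref{eq:fm} we obtain
\[ v(a_m)\geq t-(m+1)\Phi(t)-c_0\geq-m\Phi(t)-c_1. \]
We choose $t$ to the left of $J'$ when $m\geq 0$, and to the right of $J'$ when $m<0$. Since $\Phi$ is strictly increasing, \eqref{eq:fm} gives
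\[ v(a_mf_{m+1})\geq c_2|m|_\infty-c_3\quad\text{on }\cH_{J'}, \]
with $c_2>0$. Division by $\lambda+m+1$ lowers the valuation by at most $\log_p((2+|m|_\infty)/\kappa')$. So $Sf$ is bounded as required.
\end{proof}

\subsection{From closed annuli to bounded functions}

\begin{lemm}\label{lem:descent}
If $\alpha\in H^q(G,V_\sigma)$ maps to zero in $H^q(G,\Lambda(J)/p^r)$ for all $J$ and $r$, then $p\alpha=0$.
\end{lemm}

\begin{proof}
Let $Z\subset\cA$ denote a closed annulus over $K$. The $W$-module $\oo_{\Cp}$ is the completion of a free module on a basis containing $1$, so there is a $K$-linear retraction $\Cp\to K$ of norm at most $p$. It induces a $G$-equivariant $\oo(Z)$-linear retraction $\oo(Z_{\Cp})\to\oo(Z)$ of norm at most $p$. Hence $p\alpha$ maps to zero in $H^q(G,\oo^+(Z)\ell/p^r)$ for all $Z$ and $r$.

We claim that, given $Z$ and $r$, we have $\oo^+(Z')\subseteq R+p^r\oo^+(Z)$ for all large enough $Z'$. Fix an annulus $Z''$ containing $Z$ in its interior, and take $Z'\supseteq Z''$. There is an $m_0$ such that every monomial $ae^m\in\oo^+(Z'')$ with $|m|_\infty>m_0$ lies in $p^r\oo^+(Z)$. For each of the finitely many other $m$, the conditions $ae^m\in\oo^+(Z')$ and $ae^m\in R$ on $a\in K$ agree once $Z'$ is large, because $K$ is discretely valued. This proves the claim.

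Put $\mathfrak{a}=R\cap p^r\oo^+(Z)$. By the claim, the image of $\oo^+(Z')\ell/p^r$ in $\oo^+(Z)\ell/p^r$ is $V_\sigma/\mathfrak{a}V_\sigma$. So $p\alpha$ maps to zero in $H^q(G,V_\sigma/\mathfrak{a}V_\sigma)$. As $Z$ and $r$ vary, the ideals $\mathfrak{a}$ are open and $G$-stable, and their intersection is zero. Thus $V_\sigma=\varprojlim V_\sigma/\mathfrak{a}V_\sigma$. The compact $p$-adic Lie group $G$ has finite cohomology on finite modules, so its cohomology commutes with this limit. Hence $p\alpha=0$.
\end{proof}

\end{document}
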